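\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb, amsthm, amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}

\title{Adjacency to L-spaces and the knot complement problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lidman and Moore characterized the $n$-adjacencies from three-manifolds to the three-sphere. We extend their characterization to every L-space $Z$. We also show that a manifold other than $Z$ can be $n$-adjacent to $Z$ only when $n$ is below an explicit bound, which is new even for the three-sphere. The first result rests on a proof of the oriented knot complement conjecture for all L-spaces, and the second on a bound for the first Betti number in terms of twisted Heegaard Floer homology.
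\end{abstract}

\maketitle

\section{Introduction}

Adjacency began as a relation between knots: $K$ is $n$-adjacent to $K'$ when there are $n$ crossings of $K$ such that switching any nonempty set of them produces $K'$. When $K'$ is the unknot there is both a structure theorem and a finiteness theorem. Askitas and Kalfagianni \cite{AK} described all such $K$ for $n\geq 3$. Howards and Luecke \cite{HL} bounded $n$ in terms of the genus of a nontrivial $K$; see \cite{KL} for other $K'$.

Lidman and Moore \cite{LM} carried the notion over to three-manifolds. If $L\subset Y$ is an $n$-component link with a multi-slope $\alpha$, then $(Y,L,\alpha)$ \emph{realizes an $n$-adjacency} to $Z$ when surgery on each nonempty sublink of $L$ gives $Z$. The cores of the surgery on all of $L$ form a link $J\subset Z$, the \emph{core}, and the meridians of $L$ give the \emph{dual slopes} on $J$. Their main theorem treats $Z=S^3$. It says that we have an adjacency exactly when each proper sublink of $J$ is a split union of unknots with slopes $1/k$ and Hopf links with slopes $\pm(1,1/2)$. Here we extend this structure theorem to all L-spaces and prove the corresponding finiteness theorem.

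Three-manifolds are compact, connected and oriented, $Y$ and $Z$ are closed, and $\cong$ denotes orientation-preserving homeomorphism. The slopes in an adjacency are not meridians, and lens spaces $L(p,q)$ have $p\geq2$. We write $\F=\Z/2$ and $h(Y)=\dim_\F\HF(Y)$. An \emph{L-space} is a rational homology sphere with $h(Y)=|H_1(Y)|$. Examples are the manifolds with finite fundamental group and the branched double covers of non-split alternating links.

Outside $S^3$ there is a new source of adjacencies. A lens space is $p/q$-surgery on the unknot, and it is also $p/q'$-surgery whenever $q'\equiv q^{\pm1}\pmod p$. So the core of a Heegaard solid torus, which we call an \emph{axis}, has infinitely many surgeries that return the lens space. This turns out to be the only new ingredient.

\begin{definition}
A link with slopes in $Z$ is \emph{standard} if it is obtained by connected sum, away from the links, from a closed manifold containing the empty link and any number of the following:
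\begin{enumerate}
\item an unknot in $S^3$ with slope $1/k$, $k\neq0$;
\item a Hopf link in $S^3$ with slopes $\pm(1,1/2)$, in either order;
\item an axis of a lens space with a slope that returns that lens space.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
Let $Z$ be an L-space, or the connected sum of an L-space with copies of $S^1\times S^2$. Suppose that $\alpha$-surgery on a link $L\subset Y$ of $n\geq 2$ components gives $Z$, with core $J$. Then $(Y,L,\alpha)$ realizes an $n$-adjacency to $Z$ if and only if every proper sublink of $J$, with the dual slopes, is standard.
\end{theorem}

The slopes in (3) are at distance at least $p$ from the meridian, so we obtain:

\begin{corollary}
In this setting, $(Y,L,\alpha)$ realizes an integral $n$-adjacency if and only if every proper sublink of $J$ is an unlink and all dual slopes are $\pm1$.
\end{corollary}

For the finiteness theorem, let $c(Z)$ be the number of lens spaces in the prime decomposition of $Z$.

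\begin{theorem}\label{thm:finite}
Let $Z$ be as in Theorem~\ref{thm:main}. If $Y\not\cong Z$ is $n$-adjacent to $Z$, then
\[
n\leq \tfrac32\big(h(Y)+h(Z)\big)+c(Z).
\]
In particular, the only manifold that is $n$-adjacent to $Z$ for all $n$ is $Z$ itself.
\end{theorem}

Equality holds for the $3$-adjacency from the Poincar\'e sphere to $S^3$ given by the Borromean rings. The bound has to depend on $Y$, because Brunnian links give examples for every $n$ \cite{LM}. The earlier restrictions on $n$ that we know of concern $Z=S^3$ and particular $Y$: those with a nonvanishing finite-type invariant \cite{LM}, and the Poincar\'e sphere \cite{GLLM}.

Both theorems begin with the case of one component. Call $Z$ \emph{rigid} if every knot in $Z$ with a nontrivial surgery $\cong Z$ has an exterior with compressible boundary. The assertion that every $Z$ is rigid is the surgery form of the oriented knot complement conjecture \cite[Problem 1.81(D)]{Kirby}.

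\begin{theorem}\label{thm:rigid}
Every L-space is rigid, and so is its connected sum with any number of copies of $S^1\times S^2$. In particular, a knot in an L-space whose exterior is irreducible and not a solid torus is determined by its oriented complement.
\end{theorem}

For $S^3$ this is the theorem of Gordon and Luecke \cite{GL89}. Gainullin \cite{Gai} proved it for null-homologous knots in L-spaces; see also Wu \cite{Wu}. The closest earlier work is that of Lee \cite{Lee}, who proved the conjecture for manifolds with finite fundamental group, and for knots in rational homology spheres whose homology class is nonzero and isotropic. Theorem~\ref{thm:rigid} has no condition on the homology class, and its proof does not use these results. It follows the idea of Boyer and Lines \cite{BL} of comparing the Casson--Walker and Casson--Gordon invariants. The new point is a choice of characters that makes the comparison work for every knot in every rational homology sphere.

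A link with slopes in $Z$ is a \emph{self-adjacency} if surgery on each of its sublinks gives $Z$. As in \cite{LM}, adjacencies are understood through self-adjacencies.

\begin{proposition}\label{prop:self}
A link with slopes in a rigid manifold is a self-adjacency if and only if it is standard.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:dual}, the triple realizes an adjacency exactly when every proper sublink of $J$ is a self-adjacency. Apply Theorem~\ref{thm:rigid} and Proposition~\ref{prop:self}.
\end{proof}

Our proofs of Theorems~\ref{thm:main} and~\ref{thm:finite} work for every rigid $Z$. For Theorem~\ref{thm:main} rigidity is also necessary: the split union of a knot violating it with a $1$-framed unlink is a counterexample for each $n\geq2$. So the theorem for arbitrary $Z$ is equivalent to the surgery form of the conjecture above, which we do not settle. Nor do we know whether the linear growth in Theorem~\ref{thm:finite} is optimal. The two estimates behind that theorem, Theorems~\ref{thm:betti} and~\ref{thm:brunnian}, need no rigidity.

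\section{Dehn surgery}

\subsection{The dual link}\label{sec:dual}
Let $J=J_1\cup\dots\cup J_n\subset Z$ have exterior $M$, boundary tori $T_i$, meridians $\mu_i$ and slopes $\beta_i\neq\mu_i$. We write $M(\gamma)$ for a Dehn filling and $\Delta$ for the distance between slopes. For $I\subset\{1,\dots,n\}$ let $J_I$ be the corresponding sublink and $Z_I$ the result of surgery on it.

If $J$ is the core of $(Y,L,\alpha)$ with its dual slopes, then $Z_I$ is the result of surgery on the components $L_i$ with $i\notin I$. Thus, as observed in \cite{LM}, an $n$-adjacency from $Y$ to $Z$ amounts to a link $J\subset Z$ with $Z_{\{1,\dots,n\}}\cong Y$ and $Z_I\cong Z$ for all proper subsets $I$.

We will often cancel summands using the uniqueness of oriented prime decompositions. For instance, a knot exterior with compressible boundary is the connected sum of a solid torus and a closed manifold. If two of its fillings agree, then so do the two fillings of the solid torus. Hence a one-component self-adjacency in a rigid manifold is standard. Note also that a summand of a rigid manifold is rigid.

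\subsection{Linking numbers}
Suppose that $Z_{\{i\}}\cong Z$ for all $i$. Then $J_i$ is rationally null-homologous, since otherwise every nontrivial surgery would lower $b_1$. Orient $J$ and let $\ell_{ij}\in\Q$, $i\ne j$, be the linking numbers. Let $\lambda_i$ be the rational longitude of $J_i$, oriented along $J_i$, and put $p_i=\Delta(\mu_i,\lambda_i)$.

Consider two bases of the same subspace of $H_1(M;\Q)$, both consisting of integral classes. The torsion subgroups of the two quotients of $H_1(M)$ have orders whose ratio is the absolute value of the determinant of the change of basis. Applied to the exterior of $J_i$ alone, this shows that $\beta_i=\mu_i+k_i\lambda_i$ for an integer $k_i\neq0$. Put $d_i=k_ip_i$. The next lemma extends the linking number computations of \cite{LM}.

\begin{lemma}\label{lem:linking}
If $Z_{\{i,j\}}\cong Z$, then $d_id_j\ell_{ij}^2\in\{0,2\}$. If $Z_I\cong Z$ whenever $|I|\leq3$, then each component has nonzero linking number with at most one other.
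\end{lemma}

\begin{proof}
In $H_1(M;\Q)$ the $\mu_i$ are independent and $\beta_i=\mu_i+d_i\sum_{j\neq i}\ell_{ij}\mu_j$. If $Z_I\cong Z$, the principal minor of this matrix indexed by $I$ is therefore $\pm1$. For $I=\{i,j\}$ it equals $1-d_id_j\ell_{ij}^2$, which gives the first claim. If three components were linked in pairs, the rational number $d_id_jd_l\ell_{ij}\ell_{jl}\ell_{il}$ would have square $8$. If exactly two of the three pairs were linked, the minor would be $1-2-2=-3$.
\end{proof}

\subsection{Reducible fillings}
A \emph{cable space} is a Seifert fibered space over the annulus with one exceptional fiber, of order $a\geq2$. We use the following case of \cite[Theorem 6.1]{Sch}.

\begin{theorem}[Scharlemann]\label{thm:sch}
Let $X$ be irreducible, with boundary consisting of at least two tori, and let $\gamma\neq\gamma'$ be slopes on one of them, $T$. Suppose that $X(\gamma')$ has compressible boundary and $X(\gamma)$ is reducible. Then $X=C\cup X'$, where $C$ is a cable space containing $T$ and glued to $X'$ along its other boundary torus. Moreover $\gamma$ is the fiber slope and $\Delta(\gamma,\gamma')=1$.
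\end{theorem}

\begin{lemma}\label{lem:cable}
Let $X,\gamma,\gamma'$ be as in the first sentence of Theorem~\ref{thm:sch}. If $X(\gamma')$ has compressible boundary, then $X(\gamma)$ is irreducible or is the connected sum of an irreducible manifold and a lens space.
\end{lemma}

\begin{proof}
If $X(\gamma)$ is reducible, write $X=C\cup X'$. Then $X(\gamma)$ is the sum of a lens space and $X'(\delta)$, where $\delta$ is the fiber slope, while $X(\gamma')=X'(\delta')$ with $\Delta(\delta,\delta')=a\geq2$. Theorem~\ref{thm:sch} for $X'$ shows that $X'(\delta)$ is irreducible.
\end{proof}

\subsection{Twisted coefficients}
For a closed manifold $N$, let $r(N)$ be the dimension of $\HF(N)$ with twisted coefficients in the field of fractions of $\F[H_2(N)]$. Equivalently, $r(N)=\dim_\Lambda\HF(N;\Lambda_\omega)$, where $\Lambda$ is the Novikov field over $\F$ and $\omega\in H^2(N;\R)$ is \emph{generic}, that is, injective on $H_2(N;\Z)$. We need four known properties.
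\begin{enumerate}
\item[(R1)] $r(-N)=r(N)\leq h(N)$, and both $r$ and $h$ are multiplicative under connected sum.
\item[(R2)] $r(N)=0$ if and only if $N$ contains a nonseparating sphere \cite{Ni13,AL}.
\item[(R3)] If $\partial X$ is a torus and $\Delta(\gamma,\gamma')=1$, then $r(X(\gamma\pm\gamma'))\leq r(X(\gamma))+r(X(\gamma'))$.
\item[(R4)] If $K\subset W$ is null-homologous and $k\neq0$, then $|k|\,r(W_0(K))\leq r(W)+r(W_{1/k}(K))$.
\end{enumerate}

The last two come from exact triangles twisted by a closed form $\omega$ supported in the knot exterior $X$. Since $H^2(X,\partial X;\R)$ surjects onto $H^2$ of each filling, we can take $\omega$ generic on all three manifolds. Then (R3) follows from the usual triangle \cite[Section 3.1]{Ni13}. For (R4) use the triangle relating $\HF(W;\Lambda_\omega)$, $\HF(W_{1/k}(K);\Lambda_\omega)$ and $\HF(W_0(K);\Lambda_\omega[\Z/k])$; see \cite[Theorem 9.14]{OSprop} and \cite[Section 5]{HM}. A nonzero element of $\F[H_2(W_0(K))]$ acts invertibly on $\Lambda_\omega[\Z/k]$, because its lowest order term is a unit. This module is thus a vector space over the field of fractions, and the third group has dimension $|k|\,r(W_0(K))$ over $\Lambda$.

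\begin{lemma}\label{lem:sphere}
An irreducible manifold whose boundary is a torus has at most one filling that contains a nonseparating sphere.
\end{lemma}

\begin{proof}
Two reducible fillings have distance at most one \cite{GL96}. If $\gamma\ne\gamma'$ both give nonseparating spheres, then by (R2) and (R3) so do $\gamma+\gamma'$ and $\gamma-\gamma'$. These have distance two.
\end{proof}

\section{Self-adjacencies with one component}

In this section we prove Theorem~\ref{thm:rigid}. Let $E$ be the exterior of a knot in a rational homology sphere and $T=\partial E$. Let $\lambda$ be the rational longitude, let $o$ be its order in $H_1(E)$, and complete it to a basis $m,\lambda$ of $H_1(T)$. Two distinct slopes whose fillings are rational homology spheres with first homology of the same order can be written
\[
\gamma=pm+q\lambda,\qquad \gamma'=pm+q'\lambda,\qquad p>0,\quad q\neq q'.
\]
We write $s(q,p)$ for the Dedekind sum. The first step does not involve Floer homology.

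\begin{proposition}\label{prop:dedekind}
If $E(\gamma)\cong E(\gamma')$, then $s(q,p)=s(q',p)$.
\end{proposition}

\begin{proof}
\emph{Step 1: characters common to the two fillings.}
Let $H=H_1(E(\gamma))$, and let $\kappa\in H$ be the class of the core of the filling. It generates the image of $H_1(T)$, which is $H_1(T)/\langle\gamma,o\lambda\rangle$, so it has order $po$. In $H$ we have $\lambda=\pm p\kappa$ and $m=\pm q\kappa$.

For a prime $\ell$, consider the order of $\kappa$ in $H/\ell^jH$ as $j$ increases. It starts at $1$ and ends at the $\ell$-part of $po$. At each step it is multiplied by $1$ or $\ell$, because $\ell^a\kappa\in\ell^jH$ implies $\ell^{a+1}\kappa\in\ell^{j+1}H$. Working one prime at a time, we find for each divisor $c$ of $p$ a least positive integer $n_c$ such that $\kappa$ has order exactly $c$ in $H/n_cH$. Moreover $n_c\mid n_{c'}$ when $c\mid c'$.

Let $X_c$ be the group of characters $\chi\colon H\to S^1$ with $\chi^{n_c}=1$. Evaluation on $\kappa$ maps $X_c$ onto the group of $c$-th roots of unity. So $\chi(\lambda)=1$ for all $\chi\in X_c$, and $\chi\mapsto\chi(m)$ also maps $X_c$ onto the $c$-th roots of unity. Let $G_c$ be the kernel of this map. It consists of the elements of $X_c$ that are trivial on $T$, so $G_c\subset G_{c'}$ when $c\mid c'$.

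Regarded as a character of $H_1(E)$, each $\chi\in X_c$ kills $\gamma$ and $\lambda$, and hence $\gamma'$. It therefore defines a character of $H_1(E(\gamma'))$ of order dividing $n_c$. Since $H_1(E(\gamma'))$ is isomorphic to $H$, counting shows that all such characters arise in this way. Let $\rho=\eta_\chi-\eta$ be the Atiyah--Patodi--Singer invariant \cite{APS}. The homeomorphism $E(\gamma)\cong E(\gamma')$ now gives
\begin{equation}\label{eq:sum}
\sum_{\chi\in X_c}\rho(E(\gamma),\chi)=\sum_{\chi\in X_c}\rho(E(\gamma'),\chi).
\end{equation}

\emph{Step 2: comparison with a solid torus.}
Let $U$, $V$, $U'$ be solid tori with boundary $T$ and meridians $\gamma$, $\lambda$, $\gamma'$. Form a four-manifold $Q$ by attaching $E\times I$, $U\times I$, $V\times I$, $U'\times I$ to $T\times D^2$ along four disjoint arcs of $\partial D^2$, in this cyclic order. Then
\[
\partial Q=E(\gamma)\sqcup -V(\gamma)\sqcup V(\gamma')\sqcup -E(\gamma').
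\]
Each $\chi\in X_c$ extends over $Q$, and $\rho(\partial Q,\chi)=\sigma(Q)-\sigma_\chi(Q)$ by \cite[Theorem 2.4]{APS}.

Cut $Q$ in two along a copy of $U\cup_T U'$. Novikov additivity and Wall's formula \cite{Wall}, which hold with unitary coefficients \cite{CNT}, give, for a suitable sign convention,
\[
\sigma_\chi(Q)=\tau(\mathcal L_U,\mathcal L_E,\mathcal L_{U'})-\tau(\mathcal L_U,\mathcal L_V,\mathcal L_{U'}).
\]
Here $\tau$ is the Maslov triple index, and $\mathcal L_W$ is the kernel of $H_1(T;\mathbb C_\chi)\to H_1(W;\mathbb C_\chi)$. If $\chi\notin G_c$, then $H_1(T;\mathbb C_\chi)=0$ and $\sigma_\chi(Q)=0$. If $\chi\in G_c$, then $\mathcal L_U,\mathcal L_V,\mathcal L_{U'}$ are the distinct lines in $\mathbb C^2$ spanned by $\gamma,\lambda,\gamma'$. In that case the second index is a sign $\varepsilon$ independent of $\chi$ and $c$, and the first is $-1$, $0$ or $1$. For trivial $\chi$ we have $\mathcal L_E=\mathcal L_V$, so $\sigma(Q)=0$. Thus $\rho(\partial Q,\chi)$ vanishes off $G_c$, and on $G_c$ it equals $\varepsilon w(\chi)$ with $w(\chi)\in\{0,1,2\}$ and $w(1)=0$. Let $w_c$ be the average of $w$ over $G_c$. Then
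\begin{equation}\label{eq:w}
0\leq w_c<2,\qquad\text{and $w_{c'}=0$ implies $w_c=0$ when $c\mid c'$.}
\end{equation}

With its round metric, $V(\gamma)$ has $\eta$-invariant $\pm4s(q,p)$, the sign depending only on orientation conventions \cite[Proposition 2.12]{APS}. Its $c$-fold cover has $\eta$-invariant $\pm4s(q,p/c)$. So the sum of $\rho(V(\gamma),\cdot)$ over the $c$ characters of order dividing $c$ is $\pm4\big(s(q,p/c)-c\,s(q,p)\big)$, and similarly for $\gamma'$. Put $D(e)=s(q,e)-s(q',e)$ for $e\mid p$. Sum $\rho(\partial Q,\chi)$ over $X_c$, use \eqref{eq:sum}, and divide by $|G_c|$. After exchanging the names of $q$ and $q'$ if necessary, we get
\begin{equation}\label{eq:D}
4\big(c\,D(p)-D(p/c)\big)=w_c\qquad\text{for all }c\mid p.
\end{equation}

\emph{Step 3: arithmetic.}
The number $12p\,s(q,p)$ is an even integer. It is divisible by $3$ if $3\nmid p$. If $3\mid p$, then $12pq\,s(q,p)\equiv q^2+1\pmod{3p}$, so $12p\,s(q,p)\equiv\pm2\pmod 9$ according as $q\equiv\pm1\pmod3$. For these facts see \cite[Chapter 3]{Apostol}.

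Taking $c=p$ in \eqref{eq:D} gives $0\leq 12pD(p)<6$, so $12pD(p)\in\{0,2,4\}$. Suppose that $D(p)\neq0$. The congruences leave only one possibility:
\[
3\mid p,\qquad q\equiv1,\quad q'\equiv-1\pmod3,\qquad D(p)=\tfrac1{3p}.
\]
Then $D(3)=s(1,3)-s(2,3)=1/9$, and \eqref{eq:D} gives $w_{p/3}=0$. If $9\mid p$, then $w_{p/9}=0$ by \eqref{eq:w}, and \eqref{eq:D} gives $D(9)=1/27$. This is impossible, since $27s(\,\cdot\,,9)$ takes only the even values $\pm4,\pm14$.

So $3$ divides $p$ exactly once, and we turn to linking forms. The group $H_2(Q;\Q)$ is the kernel of the map $\Q^4\to H_1(T;\Q)$ given by $\lambda,\gamma,\lambda,\gamma'$, so it has dimension two. The class $(1,0,-1,0)$ is carried by a two-sided copy of $E\cup_T V$ and has square zero. Hence the intersection form, which is nondegenerate, is zero in the Witt group $W(\Q)$. The linking form of $\partial Q$ is then zero in $W(\Q/\Z)$ \cite{AHV}. The contributions of $E(\gamma)$ and $-E(\gamma')$ cancel. Since $q'\equiv-q\pmod3$, the $3$-primary part of what remains is $\pm\langle1,1\rangle$ over $\Z/3$. This form is anisotropic, a contradiction.
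\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Suppose that a nontrivial surgery on $K\subset Z$ returns $Z$. Write the exterior of $K$ as the connected sum of an irreducible manifold $E$ and a closed manifold. Then $E$ has two distinct fillings $E(\gamma)\cong E(\gamma')$, which are summands of $Z$. By Lemma~\ref{lem:sphere} they have no $S^1\times S^2$ summand, so they are L-spaces. We must show that $E$ is a solid torus.

Let $A(t)$ be the Alexander polynomial of $E$, normalized so that $A(t)=A(t^{-1})$ and $A(1)=1$. With $m,\lambda$ suitably oriented, Walker's surgery formula \cite{Walker} says that the Casson--Walker invariant of $E(pm+q\lambda)$ is
\[
C-s(q,p)+\frac{q}{p\,o^2}\Big(A''(1)+\frac{o^2-1}{12}\Big),
\]
where $C$ does not depend on the slope. Proposition~\ref{prop:dedekind} therefore gives
\begin{equation}\label{eq:neg}
A''(1)=-\frac{o^2-1}{12}\leq0.
\end{equation}

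Because $E$ has two L-space fillings, it has an L-space filling $E(\delta)$ whose core $K_\delta$ satisfies $\dim\widehat{HFK}(K_\delta)=|H_1(E(\delta))|$ \cite[Proposition 1.3]{RR}. Identify relative spin$^c$ structures with $H_1(E)$. The support $B$ of $\widehat{HFK}(K_\delta)$ is then a set of coset representatives for $\langle\delta\rangle$, and all generators have the same parity. Let $\phi\colon H_1(E)\to\Z$ be the surjection with $u=\phi(\delta)>0$. The formula for the Euler characteristic \cite[Section 2]{RR} reads
\[
\frac1{|B|}\sum_{b\in B}t^{\phi(b)}=A(t)\cdot\frac{1+t+\dots+t^{u-1}}{u},
\]
up to a power of $t$. Let $\xi=\phi(b)$ for $b$ chosen uniformly from $B$. By this formula, $\xi$ has variance $A''(1)+(u^2-1)/12$.

On the other hand, $\xi$ is uniformly distributed modulo $u$. Let $x$ be its mean, and choose $u$ consecutive integers, each of which is nearest to $x$ in its residue class. If $x_0$ is their midpoint, then
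\[
\operatorname{Var}\xi\geq\frac{u^2-1}{12}+(x-x_0)^2.
\]
By \eqref{eq:neg}, equality holds and $x=x_0$. The nearest representatives are then unique, so $\xi$ takes only these values. Thus $\max\phi(B)-\min\phi(B)=u-1$.

If $\partial E$ were incompressible, this difference would equal $u$ plus the Thurston norm of $\phi$, by \cite{Ni09}. So $\partial E$ is compressible, and $E$ is a solid torus.
\end{proof}

\section{Self-adjacencies of rigid manifolds}

We now pass from knots to links. The induction is modeled on the one in \cite{LM}.

\begin{proof}[Proof of Proposition~\ref{prop:self}]
Standard links are clearly self-adjacencies. For the converse we induct on the number $n$ of components; the case $n=1$ was noted in Section~\ref{sec:dual}. Write the exterior $M$ as the connected sum of a closed manifold and irreducible manifolds with boundary. By cancellation, each of the latter is the exterior of a self-adjacency in a summand of $Z$. So we may assume that $M$ is irreducible and $n\geq2$. We claim:

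$(*)$ \emph{If $M(\mu_i)$ and $M(\beta_i)$ both have compressible boundary, then both are irreducible.}

Otherwise Theorem~\ref{thm:sch} shows that $\Delta(\mu_i,\beta_i)=1$, and that one of the two slopes is the regular fiber of a cable space in $M$. That slope is divisible by some $a\geq2$ in $H_1(M)$. But $J_i$ is standard and the distance is one, so $J_i$ is an unknot with slope $\pm1$. Intersection with its spanning disk gives a homomorphism $H_1(M)\to\Z$ that is $\pm1$ on both $\mu_i$ and $\beta_i$. This contradiction proves $(*)$.

Let $n=2$. By rigidity and $(*)$, the four manifolds $M(\mu_i)$, $M(\beta_i)$ are solid tori. So each $J_i$ is the core of a Heegaard solid torus of $Z$, and $p_1=p_2=p$, where $p=|H_1(Z)|$. The knot $J_1$ in the solid torus $M(\mu_1)$ does not lie in a ball and has a nontrivial solid torus surgery. By Gabai \cite{Gabai89} it is a closed braid, say with $b\geq1$ strands. Then $\ell_{12}=\pm b/p$, and Lemma~\ref{lem:linking} gives $k_1k_2b^2=2$. Hence $b=1$, $M=T^2\times I$, and we may assume $(k_1,k_2)=\pm(1,2)$.

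It remains to see that $p=1$. Suppose not, and let $Z$ be $p/q$-surgery on the unknot. Surgery on $J_i$ changes a representative of $q^{\pm1}$ by $\pm k_i$ and preserves the oriented lens space. For $J_1$ this forces $q-q^{-1}\equiv\pm1\pmod p$, and in particular $p>3$. For $J_2$ it then forces $q-q^{-1}\equiv\pm2\pmod p$. These are incompatible. So $J$ is a Hopf link in $S^3$ with slopes $\pm(1,1/2)$.

Finally let $n\geq3$. Choose $i\neq j$ with $\ell_{ij}\neq0$ if there is such a pair, and arbitrarily otherwise. By Lemma~\ref{lem:linking}, $J_i$ and $J_j$ have linking number zero with the remaining components. So $J_j$ has linking number zero with the rest of $J-J_i$, both in $Z$ and in $Z_{\{i\}}$. By induction $J-J_i$ is standard in both manifolds, and in neither is $J_j$ part of a Hopf link. Each of $M(\mu_i)$ and $M(\beta_i)$ therefore has a solid torus summand and at least one further boundary torus. This contradicts $(*)$.
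\end{proof}

\section{Betti numbers and taut foliations}

This section proves the estimate on which Theorem~\ref{thm:finite} depends.

\begin{theorem}\label{thm:betti}
If a closed manifold $N$ contains no nonseparating sphere, then $b_1(N)\leq\frac32\,r(N)$.
\end{theorem}

When the Thurston norm is nondegenerate, one can count the vertices of the dual unit ball using \cite{OSgenus,Ni13}. Juh\'asz \cite{Juh} bounds the rank of sutured Floer homology by a count of this kind. The difficulty lies in nonseparating tori. We will cut along them and reglue so that the vertices belonging to the pieces are told apart by classes modulo a prime.

Let $X$ be irreducible, with boundary a possibly empty union of incompressible tori. Let $\cN(X)\subset H_2(X,\partial X;\R)$ be the null space of the Thurston norm, and let $d(X)$ be its codimension. The dual unit ball is a symmetric polytope of dimension $d(X)$ in $H^2(X,\partial X;\R)=H_1(X;\R)$ \cite{Thurston}. The number $\nu(X)$ of its vertices is thus at least $\max\{1,2d(X)\}$.

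\subsection{Counting foliations}
Recall that a nonseparating torus in an irreducible manifold is incompressible.

\begin{proposition}\label{prop:count}
Let $N$ be closed and irreducible with $b_1(N)>0$. Let $\cT$ be a possibly empty family of disjoint tori, each nonseparating, that cuts $N$ into pieces $X_j$. If no $X_j$ contains a nonseparating torus, then $r(N)\geq2\prod_j\nu(X_j)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the pieces.} Given a vertex of the dual ball of $X_j$, choose a nonzero integral class whose pairing with the ball is minimized only at that vertex. Represent it by a norm-minimizing surface $S$ with no null-homologous components and with coherently oriented boundary on each torus. No component of $S$ is a torus. By \cite[Theorem 5.5]{Gabai83}, $S$ is a union of leaves of a smooth co-oriented taut foliation that is transverse to $\partial X_j$ and has no Reeb components there. Its relative Euler class lies in the dual ball \cite{Thurston} and evaluates to $\chi(S)$ on $S$, so over $\R$ it is the given vertex.

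Fix one such foliation for each vertex. Put $X=\bigsqcup X_j$ and $\Pi=\prod\nu(X_j)$. Choosing independently on the pieces, we obtain $\Pi$ foliations of $X$ whose relative Euler classes $e_1,\dots,e_\Pi\in H_1(X)$ are distinct over $\R$.

\emph{Step 2: regluing.} The restriction of $H^1(X;\R)$ to each boundary torus is nonzero, since the kernel of $H_1(\partial X;\R)\to H_1(X;\R)$ is isotropic. So some $f\in H^1(X;\Z)$ is nonzero on every boundary torus and takes distinct values on the $e_i$. Both properties persist modulo a large prime $\ell$. The group $SL_2(\Z)$ is transitive on the nonzero vectors of $(\Z/\ell)^2$. We can therefore change the gluing maps along $\cT$ so that $f\bmod\ell$ extends over the resulting closed irreducible manifold $N'$. The $e_i$ then have distinct images in $H_1(N')$.

We have $r(N')=r(N)$, by an argument like that of \cite[Lemma 3.2]{Ni13}. A Dehn twist of a gluing map is $\pm1$-surgery on a curve in the torus, relative to the torus framing. Surgery with the torus framing itself turns the torus into a nonseparating sphere. By (R2) and (R3), the twist preserves $r$.

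\emph{Step 3: closing up the foliations.} Choose a class in $H_1(N';\R)$ with nonzero intersection number with every torus of $\cT$, and co-orient the tori so that these numbers are positive. They form a positive circulation on the graph dual to $\cT$, so each edge of that graph lies on a directed cycle.

Take one of our foliations of $X$. On a boundary torus $T$ it is a suspension, given in suitable coordinates by $dy=a(\theta,y)\,d\theta$. Extend it as a product over a collar $T\times[0,\infty)$. Apply $(\theta,y,s)\mapsto(\theta,y\pm\psi(s),s)$, where $\psi=0$ near $0$ and $\psi(s)=s$ for large $s$, and add a torus at $u=e^{-s}=0$. Near this torus the foliation is the kernel of
\[
\pm du+u\big(dy-a(\theta,y\pm\log u)\,d\theta\big).
\]
So the added torus is a leaf, and by the choice of sign it has the prescribed co-orientation. Gluing gives a co-oriented $C^{\infty,0}$ foliation $\mathcal F$ of $N'$.

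By tautness, any two interior points of a piece are joined by a positive transversal. Together with the directed cycles, this gives a closed transversal through every point of $N'$. The form $d\theta$ is nonzero on $T\mathcal F$ throughout each closed collar. On the added torus it gives the translation-invariant trivialization, which all gluing maps preserve up to homotopy. Hence the Euler class of $\mathcal F$ is dual to the image of the corresponding $e_i$. Our $\Pi$ foliations of $N'$ thus have distinct spin$^c$ structures.

\emph{Step 4: Floer homology.} The closed transversals give a closed two-form $\omega$ that is positive on $T\mathcal F$, and after a small perturbation $\omega$ is generic. By \cite{KR,Bowden}, $T\mathcal F$ is $C^0$-approximated by positive and negative contact structures. These are weakly semi-filled by $N'\times I$, with a symplectic form in the class of $\omega$. As in \cite[Theorem 4.2]{OSgenus} and \cite[Section 3.3]{Ni13}, it follows that $\HF(N';\Lambda_\omega)$ is nonzero in the spin$^c$ structure of $\mathcal F$. That summand has Euler characteristic zero because $b_1(N')>0$, so its dimension is at least two. Hence $r(N')\geq2\Pi$.
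\end{proof}

\subsection{Annuli}
To use this count we have to bound the null spaces of the pieces.

\begin{lemma}\label{lem:annuli}
Let $X$ be irreducible, with boundary consisting of at least two tori, and with no nonseparating torus. Every integral class in $\cN(X)$ is represented by disjoint essential annuli whose boundaries are coherently oriented on each torus. In particular $\partial\colon\cN(X)\to H_1(\partial X;\R)$ is injective. Unless $X=T^2\times I$, the image of $\cN(X)$ in the homology of each boundary torus has dimension at most one.
\end{lemma}

\begin{proof}
Take a representative of norm zero with the fewest boundary curves, and discard its null-homologous components. Only essential annuli remain. Two adjacent boundary curves with opposite orientations could be joined by an annulus, so there are none. For the last claim, essential annuli can be isotoped into the Seifert pieces of the JSJ decomposition \cite{JS}. There they are vertical, unless $X$ is an $I$-bundle over the torus or the Klein bottle. The latter has only one boundary component.
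\end{proof}

\begin{lemma}\label{lem:valence}
Let $N$ be closed and irreducible, and let $\cT$ be a maximal family of disjoint, pairwise non-parallel, nonseparating tori. A piece $X$ with $v$ boundary tori has $\nu(X)\geq v-1$.
\end{lemma}

\begin{proof}
We may assume $v\geq3$. If $X=P\times S^1$, with $P$ a pair of pants, then $\nu(X)=2$, so we exclude this case too. By maximality $X$ has no nonseparating torus. Orient its boundary tori as $\partial X$; each is nonzero in $H_2(N;\R)$.

Let $A$ be an annulus as in Lemma~\ref{lem:annuli}, and let $R$ be a regular neighborhood of the union of $A$ and the boundary tori that it meets. Because $\partial A$ is coherent, the frontier of $R$ is a single torus $T^*$. Also $R$ is not a product $T^2\times I$. If $T^*$ is nonseparating in $N$, then by maximality it is parallel to a component of $\partial X$ outside $R$, and $X$ is homeomorphic to $R$.

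If both ends of $A$ lie on one torus, then $T^*$ is homologous to that torus and is nonseparating. This gives $v=2$, which is excluded. So $A$ joins distinct tori $T$ and $T'$, and $R=P\times S^1$. As $X\neq P\times S^1$, the torus $T^*$ separates $N$, and $[T]+[T']=0$ in $H_2(N)$.

Suppose that a second such annulus $A'$ joins $T$ to $T''$. By Lemma~\ref{lem:annuli}, one of the classes $[A]\pm[A']$ has boundary supported on $T'\cup T''$. If $T'\neq T''$, this class is nonzero and is represented by annuli joining $T'$ to $T''$. Then any two of $[T],[T'],[T'']$ sum to zero, so $[T]=0$, which is false. Thus $T'=T''$. The class is then zero, since none of our annuli has both ends on $T'$.

So $\cN(X)$ is spanned by annuli joining disjoint pairs of boundary tori, and its dimension is at most $v/2$. Since $b_1(X)\geq v$, we get $\nu(X)\geq2d(X)\geq v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:betti}]
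First let $N$ be irreducible with $b_1(N)>0$. Choose a maximal family $\cT_0$ of disjoint tori with connected complement $X_0$, and let $s=|\cT_0|$. By Kneser--Haken finiteness it extends to a family $\cT$ as in Lemma~\ref{lem:valence}. Let the pieces $X_j$, $j\geq1$, have $v_j$ boundary tori, and put $\Pi=\prod\nu(X_j)$. By Proposition~\ref{prop:count} it suffices to show that $b_1(N)\leq3\Pi$.

If $s=0$, the norm is nondegenerate and $b_1(N)\leq\Pi/2$. If $X_0=T^2\times I$, then $b_1(N)\leq3$. Assume that neither holds. The graph dual to $\cT$ has first Betti number at least $s$, so $\sum(v_j-2)\geq2s-2$. Lemma~\ref{lem:valence} gives
\[
\Pi\geq1+\sum_j\big(\nu(X_j)-1\big)\geq2s-1.
\]

Let $\mathcal E\subset H_2(N;\R)$ consist of the classes whose restriction to each $X_j$ lies in $\cN(X_j)$. Its codimension is at most $\sum d(X_j)\leq\Pi/2$. Gluing the annuli of Lemma~\ref{lem:annuli} shows that $\mathcal E$ restricts into $\cN(X_0)$. The kernel of this restriction lies in the span of $\cT_0$. By Lemma~\ref{lem:annuli} for $X_0$, a class in the image is determined by its intersections with the $s$ tori of $\cT_0$, each of which lies in a fixed line. So $\dim\mathcal E\leq2s\leq\Pi+1$, and $b_1(N)\leq\frac32\Pi+1\leq3\Pi$.

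In general, every prime summand of $N$ is irreducible and has $r\geq1$, and those with $b_1>0$ have $r\geq2$. The theorem follows because $b_1$ is additive and $r$ is multiplicative.
\end{proof}

\section{Bounding the number of components}

We first treat Brunnian links, in an arbitrary closed manifold.

\begin{theorem}\label{thm:brunnian}
Let $J\subset Z$ be a link of $m\geq2$ components with vanishing linking numbers. Suppose that every proper sublink of $J$ is an unlink, but $J$ is not. If $Y$ is $(1/k_1,\dots,1/k_m)$-surgery on $J$, with all $k_i\neq0$, then
\[
m\,|k_1\cdots k_m|\leq\tfrac32\big(h(Y)+h(Z)\big).
\]
\end{theorem}

\begin{proof}
No sphere separates the components of $J$, for then $J$ would be an unlink. So the exterior $M$ is the connected sum of an irreducible manifold and a closed one. Discarding the closed summand preserves the hypotheses and does not increase $h(Y)$ or $h(Z)$. Thus we may assume that $M$ is irreducible. Let $N=M(\lambda_1,\dots,\lambda_m)$, so that $b_1(N)\geq m$.

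We claim that $N$ contains no nonseparating sphere. For $j<m$, the torus $T_m$ compresses in $M(\lambda_1,\dots,\lambda_{j-1},\mu_j)$, because $J-J_j$ is an unlink. Apply Lemma~\ref{lem:cable} for $j=1,\dots,m-1$, each time to the summand with boundary. We find that $M(\lambda_1,\dots,\lambda_{m-1})$ is the connected sum of an irreducible manifold $X$ and some lens spaces. Its $\mu_m$-filling is $Z\#^{m-1}(S^1\times S^2)$, so $X(\mu_m)$ contains a nonseparating sphere. By Lemma~\ref{lem:sphere}, $X(\lambda_m)$ does not. This proves the claim, and Theorem~\ref{thm:betti} gives $m\leq\frac32r(N)$.

Now put
\[
N_j=M(\lambda_1,\dots,\lambda_j,\beta_{j+1},\dots,\beta_m),\qquad
W_j=M(\lambda_1,\dots,\lambda_{j-1},\mu_j,\beta_{j+1},\dots,\beta_m).
\]
Then $N_0=Y$, $N_m=N$ and $W_j\cong Z\#^{j-1}(S^1\times S^2)$. The knot $J_j\subset W_j$ is null-homologous with longitude $\lambda_j$, so (R4) gives $|k_j|\,r(N_j)\leq r(N_{j-1})+r(W_j)$. Since $r(W_j)=0$ for $j\geq2$, we obtain
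\[
|k_1\cdots k_m|\,r(N)\leq r(Y)+r(Z)\leq h(Y)+h(Z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We may assume $n\geq4$. Let $J$ be the core of the adjacency. Its proper sublinks are standard by Theorem~\ref{thm:main}, so each contains at most $c(Z)$ axes. Let $a$ be the number of axes in $J$. If $a=n$, then $n\leq c(Z)+1$ and we are done. Otherwise $a\leq c(Z)$, and it suffices to prove
\[
n-a\leq\tfrac32\big(h(Y)+h(Z)\big).
\]
The right side is at least $3$, so assume $n-a\geq4$.

By Lemma~\ref{lem:linking}, the pairs of components with nonzero linking number are disjoint. Say there are $g$ of them; each is a Hopf link. Let $I$ index the axes together with the component of slope $\pm1$ in each Hopf link. Let $J'\subset Z_I\cong Z$ consist of the other $m=n-a-g\geq2$ components. Its linking numbers vanish, because no component of $J_I$ links two components of $J'$.

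The union of $J_I$ with a proper sublink of $J'$ is standard. It follows that every proper sublink of $J'$ is an unlink in $Z_I$ with slopes $1/k$, and that the $g$ components left from Hopf links have $|k|=2$. Surgery on $J'$ gives $Y\not\cong Z$, so $J'$ is not an unlink. Theorem~\ref{thm:brunnian} now gives
\[
n-a=m+g\leq2^gm\leq\tfrac32\big(h(Y)+h(Z)\big).\qedhere
\]
\end{proof}

\end{document}
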